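# Global Stability and Sharp Relaxation of Planar Fronts for the Cahn–Hilliard Equation in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar front of the Cahn–Hilliard equation in $\mathbb R^d$, $d=2,3$, attracts every solution whose initial perturbation lies in $L^1\cap H^1$, whatever its size or shape. The excess energy is $O(t^{-(d+1)/3})$, uniformly for bounded sets of such perturbations. Multiplied by $t^{(d+1)/3}$, it converges to an explicit positive multiple of the squared excess mass, so the exponent is sharp. The perturbation approaches a self-similar profile that spreads along the front on the scale $t^{1/3}$.

## 1. Introduction

The Cahn–Hilliard equation
$$
u_t=\Delta\mu,\qquad \mu=-\Delta u+u^3-u\qquad\text{in }\mathbb R^d\times(0,\infty)\tag{1.1}
$$
is the basic model of phase separation with conserved mass [2]. Its simplest nonconstant equilibrium is the planar front $v=\tanh(x_d/\sqrt2)$. The stability of this front is delicate, because the equation has no comparison principle and its linearization has no spectral gap.

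For small, spatially localized perturbations the problem is well understood. Stability on the line was proved by Bricmont, Kupiainen and Taskinen [1] and by Carlen, Carvalho and Orlandi [3]. Korvola, Kupiainen and Taskinen [6] treated $d\ge3$ and established the anomalous length scale $t^{1/3}$, with a self-similar profile. Howard [5] proved stability for $d\geq 2$ by pointwise estimates of the Green function.

For large perturbations, Otto and Westdickenberg [10] and Otto, Scholtes and Westdickenberg [8] obtained optimal rates on the line, when the energy is too small to create two additional fronts. In higher dimensions, relaxation rates were obtained for the sharp interface limit of (1.1), the Mullins–Sekerka flow. This was done first for graphs in the plane [4], and then by Otto, Schubert and Westdickenberg [9] for large data in two and three dimensions. Equation (1.1) has the further difficulty that mass can also be stored in the two bulk phases. There it spreads on the scale $t^{1/2}$, and it is exchanged with the interface.

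In this paper we solve the large data problem for (1.1) in dimensions two and three. We assume only that $u_0-v\in L^1\cap H^1$, so the initial state may contain droplets, overhangs and regions of the unstable mixture. With $M=\int(u_0-v)\,dx$, we prove that the excess energy satisfies
$$
\lim_{t\to\infty}tE(t)=\frac{M^2}{24\pi}\quad(d=2),\qquad
\lim_{t\to\infty}t^{4/3}E(t)=\frac{\Gamma(4/3)M^2}{48\pi\sigma^{1/3}}\quad(d=3),
$$
where $\sigma=2\sqrt2/3$ is the surface tension. We also show that the self-similar profile found in [6] for small data describes all these solutions in $L^2$. As far as we know, stability of the front in $\mathbb R^2$ or $\mathbb R^3$ has not previously been proved without a smallness assumption.

As in [9], we separate the times of large dissipation from those at which the interface is a graph. We obtain the graph structure from a Liouville theorem based on Modica's inequality [7]. The decay then follows from Schonbek's Fourier splitting method [11], used with one radius for the interface and another for the bulk. Smallness is replaced by an a priori bound of order $t^{1/5}$ on the height of the interface. This height is negligible on the scale $t^{1/3}$, so the decay exponent can be raised step by step from zero to its optimal value.

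Section 2 contains the energy law and the notation. Section 3 describes the states with small dissipation. The decay estimate is proved in Section 4, and the exact asymptotics in Section 5.

Throughout, $K$ is a fixed bound for $\|u_0-v\|_{L^1}+\|u_0-v\|_{H^1}$. The letter $C$ and the symbol $\lesssim$ stand for constants that depend only on $K$. Dependence on a further parameter is shown by a subscript.

## 2. The equation around a planar front

Let $d\in\{2,3\}$, $n=d-1$ and $x=(y,z)\in\mathbb R^n\times\mathbb R$. Set
$$
g(s)=\frac{1-s^2}{\sqrt2},\qquad G=\frac{g^2}2,\qquad \Psi(s)=\int_0^s g,\qquad v(z)=\tanh\frac z{\sqrt2}.
$$
Then $v'=g(v)$, $v''=G'(v)$ and $\int v'^2dz=\sigma$. We write $w=u-v$ and $w_0=u_0-v$. The $L^2$ norm in all variables is $\|\cdot\|$, and the $L^2$ norm in $z$ at fixed $y$ is $|\cdot|_z$.

### 2.1. The energy law

Define the excess energy and the dissipation by
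$$
E=\frac12\int\big(|\nabla_yu|^2+b^2\big)dx,\qquad b=u_z-g(u),\qquad D=\|\nabla\mu\|^2 .
$$
Suppose that $w\in H^k$ for all $k$. Integrating $\frac12b^2=\frac12u_z^2+G(u)-\partial_z\Psi(u)$ in $z$ gives
$$
\int\Big(\frac12u_z^2+G(u)\Big)dz=\sigma+\frac12|b|_z^2,\tag{2.1}
$$
$$
E=\int\Big(\frac12|\nabla w|^2+G(u)-G(v)-G'(v)w\Big)dx.\tag{2.2}
$$
The chemical potential can be written in the two forms
$$
\mu=-\Delta w+G'(u)-G'(v)=-\Delta_yu-b_z+\sqrt2\,ub.\tag{2.3}
$$

**Lemma 1.** *For $w_0\in H^1$, equation (1.1) has a unique solution with $w\in C([0,\infty);H^1)$. For $t>0$, $w$ is smooth with values in every $H^k$. For $0\le s\le t$,*
$$
E(t)+\int_s^tD=E(s),\qquad \|\nabla w\|^2\le2E+\|w\|^2,\qquad \|w(t)\|\le e^{C(t-s)}\|w(s)\|.\tag{2.4}
$$

*Proof.* The map $w\mapsto G'(v+w)-G'(v)$ is locally Lipschitz from $H^1$ to $L^2$, and $\|\Delta e^{-t\Delta^2}\|_{L^2\to H^1}\le Ct^{-3/4}$ for $t\le1$. The standard contraction and bootstrap arguments give a unique local solution. It is smooth for $t>0$ and continues as long as $\|w\|_{H^1}$ stays finite.

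The first two statements in (2.4) follow from (2.2), (2.3) and $G''\ge-1$. For the third, we compute
$$
\frac12\frac d{dt}\|w\|^2=-\|\Delta w\|^2-\int(3u^2-1)|\nabla w|^2-3\int(u+v)v'ww_z .
$$
Since $3|uv'ww_z|\le3u^2w_z^2+Cw^2$, the right side is at most $-\|\Delta w\|^2+C\|w\|_{H^1}^2\le C\|w\|^2$. Thus (2.4) holds, and it excludes blow-up. ∎

By (2.2), $E(0)\le E_0$ for a constant $E_0$ depending only on $K$. In particular $E\lesssim\sqrt E$, which we use without comment.

We also need the classical spectral gap of the front. The operator $-\partial_z^2+G''(v)$ is nonnegative, its kernel is spanned by $v'$, and the rest of its spectrum lies in $[3/2,\infty)$. Hence, for some $c>0$,
$$
\int\big(\varphi_z^2+G''(v)\varphi^2\big)dz\ge c\int(\varphi_z^2+\varphi^2)\,dz\qquad\text{if }\int\varphi v'dz=0.\tag{2.5}
$$

### 2.2. Interface modes and bulk modes

A hat denotes the Fourier transform in $y$, that is, $\hat F(\xi)=\int Fe^{-i\xi\cdot y}dy$. Let $\nu(y)=\mu(y,0)$. The trace inequality reads
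$$
\int|\xi||\hat\nu|^2d\xi\lesssim D.\tag{2.6}
$$
For $k=(\xi,\kappa)\in\mathbb R^n\times\mathbb R$ define
$$
SF(k)=\int_{\{\kappa z>0\}}\hat F(\xi,z)\sin(\kappa z)\,dz.
$$
This combines the sine transforms of the two half-spaces, so $S$ is a multiple of an isometry of $L^2(\mathbb R^d)$. Integrating by parts twice, respectively once, gives
$$
S(\Delta F)=-|k|^2SF+|\kappa|\hat F(\xi,0),\qquad \big\||k|^{-1}S(\Delta F)\big\|\lesssim\|\nabla F\|.\tag{2.7}
$$
For functions of $\xi$ or of $k$, we write $\|\cdot\|_{\le R}$ and $\|\cdot\|_{>R}$ for the $L^2$ norms inside and outside the ball of radius $R$.

The interface modes and the bulk modes of the solution are
$$
m(\xi,t)=\int\hat w(\xi,z,t)e^{-|\xi||z|}dz,\qquad a(k,t)=Sw(k,t).
$$
They are defined whatever the shape of the interface. Initially both are bounded by $\|w_0\|_{L^1}$. By (1.1),
$$
m_t=-2|\xi|\hat\nu,\qquad a_t=S(\Delta\mu)=-|k|^2S\mu+|\kappa|\hat\nu.\tag{2.8}
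$$

## 3. States with small dissipation

Time plays no role in this section. A *state* is a function $u$ such that $u-v\in H^k$ for all $k$ and $E\le E_0$. For a state we put
$$
\eta=\|\nabla_yu\|_\infty+\|b\|_\infty .
$$

### 3.1. Flatness

**Lemma 2.** *Every state satisfies*
$$
\|\mu\|_{H^1}^2\lesssim E+D.\tag{3.1}
$$
*For every $\delta>0$ there is $\varepsilon>0$, depending only on $\delta$ and $K$, such that $D\le\varepsilon$ implies $\eta\le\delta$.*

*Proof.* **Step 1** (Local bounds). By (2.1), the norms $\|u\|_{H^1(Q)}$ are bounded uniformly over unit cubes $Q$. Using $H^1(Q)\subset L^4(Q)$ and summing over cubes, we get $\|u\mu\|\lesssim\|\mu\|_{H^1}$. Testing the second form of (2.3) with $\mu$ gives $\|\mu\|^2\lesssim\sqrt E\,\|\mu\|_{H^1}$, which proves (3.1).

**Step 2** (Compactness). Suppose that states $u_j$ have $D_j\to0$ and $\eta_j>\delta$. Translate them so that $|\nabla_yu_j(0)|+|b_j(0)|\ge\delta/2$. The bounds of Step 1 are invariant under translations, and (3.1) implies $\mu_j\rightharpoonup0$ in $H^1(\mathbb R^d)$.

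Interior estimates for $\Delta u_j=G'(u_j)-\mu_j$ bound $u_j$ uniformly in $H^2(Q)\subset L^\infty(Q)$, and then in $H^3(Q)$. Hence a subsequence converges in $C^1_{\rm loc}$ to an entire solution $U$ of $\Delta U=G'(U)$, with $U$ and $\nabla U$ bounded. The functions $\nabla_yU$ and $B=U_z-g(U)$ lie in $L^2(\mathbb R^d)$ and do not both vanish at the origin.

**Step 3** (Liouville theorem). Modica's theorem [7] states that a bounded entire solution of $\Delta U=G'(U)$, with $G$ smooth and nonnegative, satisfies $|\nabla U|^2\le2G(U)$. Therefore
$$
T:=G(U)+\tfrac12|\nabla_yU|^2-\tfrac12U_z^2\ge|\nabla_yU|^2,\qquad T_z=\operatorname{div}_y(U_z\nabla_yU).
$$
Moreover, $T=\frac12|\nabla_yU|^2-\frac12B^2-Bg(U)$ belongs to $L^2(\mathbb R^d)$. The inequality $U_z^2\le B^2+2\partial_z\Psi(U)$ gives $\int_{|y|<2r}U_z^2\,dx\lesssim r^n$ for $r\ge1$.

Let $\chi_r(y)\geq 0$ be a standard cutoff, equal to one for $|y|\le r$ and to zero for $|y|\ge2r$. Since $T\in L^2$, the integral $\int T\chi_r\,dy$ tends to zero along some sequence $z\to\infty$. Thus, for every $z_0$,
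$$
\int T(y,z_0)\chi_r\,dy\le\int|U_z||\nabla_yU||\nabla\chi_r|\,dx\lesssim r^{n/2-1}\|\nabla_yU\|_{L^2(|y|>r)} .
$$
Since $n\le2$, the right side tends to zero as $r\to\infty$. Hence $\nabla_yU=0$. Then $B$ is independent of $y$ and square integrable, so $B=0$. This contradicts Step 2. ∎

### 3.2. The interface

For a function $h(y)$ we write $V=v(z-h(y))$, $V'=v'(z-h(y))$ and $V''=v''(z-h(y))$.

**Lemma 3.** *There is $\eta_0\in(0,\frac12]$ such that every state with $\eta\le\eta_0$ has a unique decomposition*
$$
u=V+f,\qquad\int fV'dz=0\quad\text{for all }y.
$$
*The function $h$ is smooth, belongs to $H^2\cap L^\infty$, and satisfies $\|\nabla h\|_\infty\le1$. With $\Lambda=2+\|h\|_\infty$,*
$$
\|f\|_\infty+\|\nabla h\|_\infty\lesssim\eta,\qquad\|f\|_{H^1}+\|\nabla h\|\lesssim\sqrt E,\tag{3.2}
$$
$$
\big|\sqrt{2E}-\sqrt\sigma\,\|\nabla h\|\big|\lesssim\|f\|_{H^1},\qquad\|\nabla^2h\|^2\lesssim\sqrt{DE}+\eta E,\tag{3.3}
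$$
$$
\|w\|_{H^1}\lesssim\|h\|+\sqrt E,\qquad\|h\|\lesssim\Lambda(\|w\|+\sqrt E),\qquad\Lambda\lesssim1+\|h\|.\tag{3.4}
$$

*Proof.* Fix $y$, let $z_0$ be a zero of $u(y,\cdot)$, and put $f_0=u-v(\cdot-z_0)$. Variation of constants in $u_z=g(u)+b$ gives
$$
f_0(z)=\int_{z_0}^z\frac{v'(z-z_0)}{v'(s-z_0)}\Big(b-\frac{f_0^2}{\sqrt2}\Big)(s)\,ds.
$$
The kernel is at most $4e^{-\sqrt2|z-s|}$. For small $\eta$, a continuity argument in $z$ gives $\|f_0\|_\infty\lesssim\eta$. Young's inequality then gives $|f_0|_z\lesssim|b|_z$.

The orthogonality condition means $p(y,h(y))=0$, where $p(y,s)=\int u(y,z)v'(z-s)\,dz$. As a function of $s$, $p$ is within $O(\eta)$ in $C^1$ of $\int v(z+s-z_0)v'(z)\,dz$. The latter function has a positive derivative and vanishes at $s=z_0$. Hence $p(y,\cdot)$ has exactly one zero $h(y)$, the derivative $p_s$ is bounded below there, and $|h-z_0|\lesssim\min(\eta,|b|_z)$. Since $f_z=b+g(u)-g(V)$, we obtain
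$$
\|f\|_\infty\lesssim\eta,\qquad |f|_z+|f_z|_z\lesssim|b|_z.
$$

By the implicit function theorem, $h$ is smooth and
$$
\Big(\sigma+\int f_zV'dz\Big)\nabla h=-\int V'\nabla_yu\,dz.\tag{3.5}
$$
Thus $|\nabla h|\lesssim\min(\eta,|\nabla_yu|_z)$. The identities $\nabla_yu=-V'\nabla h+\nabla_yf$ and $b=f_z-g(u)+g(V)$ now give (3.2) and the first part of (3.3).

Differentiating $p(y,h(y))=0$ twice gives $|\nabla^2h|\lesssim|\nabla_y^2u|_z+\eta|\nabla h|$. Since $-\partial_z^2+G''(V)\ge0$ and $|G''(u)-G''(V)|\lesssim\eta$,
$$
\sqrt{2DE}\ge\int\nabla_y\mu\cdot\nabla_yu=\int\big(|\nabla\nabla_yu|^2+G''(u)|\nabla_yu|^2\big)\ge\|\nabla_y^2u\|^2-C\eta E.
$$
This proves the second part of (3.3).

Finally, $\min(|h|,1)\lesssim|V-v|_z\lesssim|h|$, and $V-v=w-f\in L^2$. Because $h$ is $1$-Lipschitz, it follows that $h\in L^2\cap L^\infty$ and $\|h\|_\infty^{n+2}\lesssim\|h\|^2$. Together with (2.4), these facts give (3.4). ∎

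The next lemma makes three approximate relations precise: the Gibbs–Thomson law $2\nu\approx\sigma\Delta h$, the mass relation $m\approx-2\hat h$, and the bulk relation $\mu\approx2w$.

**Lemma 4.** *Let $\eta\le\eta_0$. There are functions $q_0,q_1,q_2$ of $\xi$ such that*
$$
\big|2\hat\nu+\sigma|\xi|^2\hat h\big|\le C|\xi|E+q_0,\qquad\|q_0\|_{\le1}\lesssim\sqrt{\Lambda D},\tag{3.6}
$$
$$
|m+2\hat h|\le\Lambda^{3/2}q_1+|\xi|^{-1/2}q_2,\qquad\|q_1\|+\|q_2\|\lesssim\sqrt E.\tag{3.7}
$$
*Moreover, for $0<\rho\le1$,*
$$
\|S\mu-2a\|_{\le\rho}\lesssim(\rho\Lambda)^{3/2}(\|h\|+\sqrt E)+\rho\sqrt E.\tag{3.8}
$$

*Proof.* We have
$$
\mu u_z=\partial_z\big(G(u)+\tfrac12|\nabla_yu|^2-\tfrac12u_z^2\big)-\operatorname{div}_y(u_z\nabla_yu).
$$
Integrating in $z$ and using (3.5), we find
$$
\int\mu u_z\,dz=\sigma\Delta h-\operatorname{div}J,\qquad J=\int f_z(\nabla_yu-V'\nabla h)\,dz,\qquad\|J\|_{L^1}\lesssim E.
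$$
On the other hand,
$$
\int\mu u_z\,dz=2\nu+\int(\mu-\nu)V'dz-\int\mu_zf\,dz.
$$
Since $|\mu-\nu|\le|z|^{1/2}|\mu_z|_z$, the second term on the right has $L^2$ norm at most $C\sqrt{\Lambda D}$. The third has $L^1$ norm at most $C\sqrt{DE}$, which bounds its Fourier transform pointwise. This proves (3.6).

For the other two estimates put $\|F\|_*=\int|z|\,\|F(\cdot,z)\|_{L^2_y}dz$. By the Cauchy–Schwarz inequality, $\|F\|_*\lesssim\Lambda^{3/2}\|e^{|z|/\Lambda}F\|$. For $|s|\le\Lambda$ we have $e^{|z|/\Lambda}v'(z-s)\lesssim e^{-|z-s|/2}$. Writing $V-v=-\int_0^hv'(z-s)\,ds$, we obtain
$$
\|V-v\|_*\lesssim\Lambda^{3/2}\|h\|,\qquad\|V'\nabla h\|_*+\|V'f\|_*\lesssim\Lambda^{3/2}\sqrt E.\tag{3.9}
$$

Since $\int(V-v)\,dz=-2h$, for every $\lambda>0$ we have
$$
\int\hat we^{-\lambda|z|}dz+2\hat h=\int\widehat{(V-v)}\,(e^{-\lambda|z|}-1)\,dz+\int\hat fe^{-\lambda|z|}dz.\tag{3.10}
$$
Take $\lambda=|\xi|$ and note that $|\xi||\widehat{(V-v)}|=|\widehat{V'\nabla h}|$. Then (3.7) holds with $q_1=\int|z||\widehat{V'\nabla h}|\,dz$ and $q_2=|\hat f|_z$, by (3.9) and (3.2).

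Finally, let $P(s)=s^3-3s$. By (2.3),
$$
\mu-2w=-\Delta w+\big[P(V)-P(v)-3\sqrt2\,V'f\big]+\big[3Vf^2+f^3\big].
$$
By (2.7), $\|S(\Delta w)\|_{\le\rho}\lesssim\rho^{3/2}\|w\|_{H^1}$, and we apply (3.4). The inequality $|\sin\kappa z|\le|\kappa z|$ gives $\|SF\|_{\le\rho}\lesssim\rho^{3/2}\|F\|_*$, so (3.9) controls the first bracket. The second bracket has $L^1$ norm at most $CE$, and so contributes at most $C\rho^{d/2}E\lesssim\rho\sqrt E$. This proves (3.8). ∎

### 3.3. Control of the high frequencies

**Lemma 5.** *Let $\eta\le\eta_0$, $0<R\le1/\Lambda$ and $\rho=R^{3/2}$. Then*
$$
\|f\|_{H^1}^2+\big\||\xi|\hat h\big\|_{>R}^2\lesssim R^{-3}D+\|S\mu\|_{\le\rho}^2+(\eta+R)^{1/3}E.\tag{3.11}
$$

*Proof.* Put $R_0=(\eta+R)^{1/3}\in[R,1]$. By (3.6) and (2.6),
$$
\int_{R<|\xi|\le R_0}|\xi|^2|\hat h|^2\lesssim R^{-3}D+R_0^nE^2+R^{-2}\Lambda D\lesssim R^{-3}D+R_0E.
$$
By (3.3) and $\sqrt{DE}\le R^{3/2}(R^{-3}D+E)$,
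$$
\big\||\xi|\hat h\big\|_{>R_0}^2\lesssim R_0^{-2}(\sqrt{DE}+\eta E)\lesssim R^{-3}D+R_0E.
$$

We turn to $f$. Differentiating the orthogonality condition gives $\int V'\nabla_yf\,dz=\nabla h\int V''f\,dz$. Hence
$$
\int\mu f=\int\Big(|\nabla f|^2+\big(G'(V+f)-G'(V)\big)f\Big)-\int|\nabla h|^2V''f.
$$
By (2.5) and (3.2), this implies $\|f\|_{H^1}^2\lesssim\|\mu\|^2+\eta E$.

It remains to bound $\|S\mu\|_{>\rho}$. By (2.7), $S\mu=|k|^{-2}(|\kappa|\hat\nu-S(\Delta\mu))$. Integration in $\kappa$ gives
$$
\|S\mu\|_{>\rho}^2\lesssim\rho^{-2}D+\int\frac{|\hat\nu|^2}{\max(\rho,|\xi|)}\,d\xi.
$$
By (2.6), the region $|\xi|>R$ contributes at most $CR^{-2}D$ to the integral. By (3.6), the region $|\xi|\le R$ contributes at most $C(RE+\Lambda D/\rho)$. Since $\Lambda/\rho\le R^{-3}=\rho^{-2}$, the proof is complete. ∎

By (3.3), $E\lesssim\|f\|_{H^1}^2+\|\nabla h\|^2$. When $\eta$ and $R$ are small, the last term of (3.11) can therefore be absorbed. Thus there is $\eta_1\in(0,\eta_0]$, depending only on $K$, such that
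$$
E\lesssim R^{-3}D+\big\||\xi|\hat h\big\|_{\le R}^2+\|S\mu\|_{\le\rho}^2\qquad\text{if }\eta\le\eta_1,\ R\le\min(\eta_1,1/\Lambda).\tag{3.12}
$$

## 4. Decay estimates

This section proves the first main result. We use the abbreviations
$$
L=L(t)=(1+t)^{1/3},\qquad\alpha_*=\frac{d+1}2=1+\frac n2\le2 .
$$

**Theorem 6.** *Let $d\in\{2,3\}$ and $\|u_0-v\|_{L^1}+\|u_0-v\|_{H^1}\le K$. There is a constant $C$, depending only on $K$, such that the solution of (1.1) satisfies*
$$
E(t)\le C(1+t)^{-(d+1)/3}\qquad\text{for all }t\ge0.
$$

Let $\varepsilon$ be given by Lemma 2 for $\delta=\eta_1$. Call a time $t>0$ *good* if $D(t)\le\varepsilon$, and *bad* otherwise. By (2.4), the set of bad times has measure at most $E_0/\varepsilon$. The quantities $h$, $f$ and $\Lambda$ are used only at good times.

The proof rests on three lemmas. The first uses no decay.

**Lemma 7.** *At every good time,*
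$$
\Lambda\lesssim L^{3/5}.\tag{4.1}
$$
*Moreover, for $0<\lambda\le1$,*
$$
\|\hat h\|_{\le\lambda}\lesssim\lambda^{n/2}+\lambda^{1/2}\int_0^t\sqrt{D_\lambda}\,ds+\lambda^{-1/2}\sqrt E+\lambda\Lambda^{3/2}\|h\|,\tag{4.2}
$$
*where $D_\lambda=\int_{|\xi|\le\lambda}|\widehat{\nabla\mu}|_z^2\,d\xi\lesssim D$.*

*Proof.* Let $H=|h(y_0)|$. We may assume that $H$ exceeds a large constant. Then $h$ has one sign and $|h|\ge H/2$ on the ball $|y-y_0|\le\ell$, for the following radius $\ell\geq H/2$:

- if $n=1$, take $\ell=cH^2$ with $c$ small, using $\|h'\|\lesssim1$;
- if $n=2$, take $\ell=H/2$, using $\|\nabla h\|_\infty\le1$.

Let $0\le\varphi\le1$ be a standard cutoff, supported in the ball of radius $\ell$ about $(y_0,0)$ and equal to one on the concentric ball of radius $3\ell/4$. The function $V-v$ has one sign on the support of $\varphi$. Also $|V-v|\ge1/2$ when $|y-y_0|\le\ell/2$ and $0\le z\operatorname{sign}h(y_0)\le H/4$. Using $V-v=w-f$ and equation (1.1), we get
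$$
\ell^nH\lesssim\Big|\int(V-v)\varphi\Big|\le\|w_0\|_{L^1}+\|\nabla\varphi\|\int_0^t\sqrt D\,ds+\|f\|\|\varphi\|\lesssim1+\ell^{d/2-1}\sqrt t+\ell^{d/2}.
$$
This gives $H\lesssim1+t^{1/6}$ for $n=1$ and $H\lesssim1+t^{1/5}$ for $n=2$, which proves (4.1).

For (4.2), put $m_\lambda=\int\hat we^{-\lambda|z|}dz$, so that $|m_\lambda(\xi,0)|\le K$. For $|\xi|\le\lambda$, equation (1.1) and one integration by parts give $|\partial_tm_\lambda|\lesssim\lambda^{1/2}|\widehat{\nabla\mu}|_z$. Hence $\|m_\lambda\|_{\le\lambda}$ is controlled by the first two terms of (4.2). By (3.9) and (3.10), $\|m_\lambda+2\hat h\|$ is controlled by the last two. ∎

We now make the induction hypothesis that, for some $\alpha\in[0,\alpha_*]$,
$$
E(t)\lesssim L(t)^{-2\alpha}\qquad\text{for all }t\ge0.\tag{4.3}
$$
It holds for $\alpha=0$. By the Cauchy–Schwarz inequality and (2.4), the integral of $\sqrt D$ over $\{2^j\le1+s\le2^{j+1}\}$ is at most $C(2^{j/3})^{3/2-\alpha}$. Consequently
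$$
\int_0^t\sqrt E\,ds\lesssim L^{3-\alpha},\qquad I(t):=\int_0^tL(s)^{3/10}\sqrt{D(s)}\,ds\lesssim1+L^{19/10-\alpha}.\tag{4.4}
$$

**Lemma 8.** *Assume (4.3). At every good time,*
$$
\Lambda^{3/2}(\|h\|+\sqrt E)\lesssim L^{2-\alpha}.\tag{4.5}
$$
*If $\alpha\ge1$, then also $\Lambda+\|h\|\lesssim1$.*

*Proof.* Let $\beta=\min(\alpha,1)$. The dyadic estimate above gives $\int_0^t\sqrt D\lesssim L^{3/2-\beta}$. Apply (4.2) with $\lambda=1/L$, together with (4.1) and $\|\hat h\|_{>\lambda}\lesssim L\sqrt E$. The result is
$$
\|h\|\lesssim L^{1-\beta}+L^{-1/10}\|h\|.
$$
Thus $\|h\|\lesssim L^{1-\beta}$ after a time that depends only on $K$. Before that time, the same bound follows from (3.4), (4.1) and (2.4).

If $\alpha\le1$, then (4.1) bounds the left side of (4.5) by $CL^{19/10-\alpha}$. If $\alpha\ge1$, then $\|h\|\lesssim1$, so $\Lambda\lesssim1$ by (3.4). In this case (4.5) holds because $\alpha\le2$. ∎

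We next compare the two families of modes with the linear evolutions
$$
m^0(\xi,t)=e^{-\sigma|\xi|^3t/2}m(\xi,0),\qquad a^0(k,t)=e^{-2|k|^2t}a(k,0).
$$

**Lemma 9.** *Assume (4.3). Let $A\ge1$, $R=A/L(t)$ and $\rho=R^{3/2}$, with $t$ so large that $R\le1$. Then*
$$
\|m(t)-m^0(t)\|_{\le R}\lesssim_AL^{-1}+L^{9/10-\alpha},\qquad\|a(t)-a^0(t)\|_{\le\rho}\lesssim_AL^{-\alpha-1/4}.\tag{4.6}
$$

*Proof.* In this proof $L$, $R$ and $\rho$ are fixed at their values at time $t$, and $s$ ranges over $(0,t)$. By (2.8),
$$
m_t+\frac\sigma2|\xi|^3m=|\xi|X,\qquad a_t+2|k|^2a=Y,
$$
where
$$
X=\frac\sigma2|\xi|^2m-2\hat\nu,\qquad Y=|k|^2(2a-S\mu)+|\kappa|\hat\nu.
$$
Duhamel's formula gives
$$
\|m(t)-m^0(t)\|_{\le R}\le R\int_0^t\|X\|_{\le R}\,ds,\qquad\|a(t)-a^0(t)\|_{\le\rho}\le\int_0^t\|Y\|_{\le\rho}\,ds.\tag{4.7}
$$

**Step 1** (Good times). Write $X=\frac\sigma2|\xi|^2(m+2\hat h)-(2\hat\nu+\sigma|\xi|^2\hat h)$. By (3.6), (3.7) and (4.1),
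$$
\begin{aligned}
\|X(s)\|_{\le R}&\lesssim(R^2\Lambda^{3/2}+R^{3/2})\sqrt E+\sqrt{\Lambda D}\\
&\lesssim_AL^{-11/10}\sqrt{E(s)}+L(s)^{3/10}\sqrt{D(s)}.
\end{aligned}\tag{4.8}
$$
By (3.6), we also have $\|\hat\nu\|_{\le\rho}\lesssim\rho\sqrt E+\sqrt{\Lambda D}$. Together with (3.8), (4.5) and $L(s)^{2-\alpha}\le L^{2-\alpha}$, this gives
$$
\|Y(s)\|_{\le\rho}\lesssim_A\rho^{7/2}L^{2-\alpha}+\rho^{5/2}\sqrt{E(s)}+\rho^{3/2}L(s)^{3/10}\sqrt{D(s)}.\tag{4.9}
$$

**Step 2** (Bad times). For all $s\le t$, (2.6)–(2.8) and $\int_0^t\sqrt D\lesssim L^{3/2}$ give
$$
\|m(s)\|_{\le R}\lesssim1+R^{1/2}L^{3/2}\lesssim_AL,\qquad\|a(s)\|_{\le\rho}\lesssim1+\rho L^{3/2}\lesssim_A1.
$$
At a bad time we have $1\lesssim\sqrt D$, and so $\|\mu\|+\|\nu\|\lesssim\sqrt D$ by (3.1). The definitions of $X$ and $Y$ then yield
$$
\|X\|_{\le R}\lesssim_A\sqrt D,\qquad \|Y\|_{\le\rho}\lesssim_A\rho^{3/2}\sqrt D.
$$
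Hence the final bound in (4.8), and the bound (4.9), hold at bad times as well.

**Step 3** (Integration). By (4.4) and $\rho=A^{3/2}L^{-3/2}$,
$$
\int_0^t\|X\|_{\le R}\,ds\lesssim_A1+L^{19/10-\alpha},
$$
$$
\int_0^t\|Y\|_{\le\rho}\,ds\lesssim_AL^{-\alpha-1/4}+L^{-\alpha-3/4}+L^{-9/4}(1+L^{19/10-\alpha}).
$$
Since $\alpha\le2$, inserting these bounds in (4.7) proves (4.6). ∎

*Proof of Theorem 6.* Assume (4.3), and put $\alpha'=\min(\alpha_*,\alpha+\frac1{10})$. Let $R=A/L$ and $\rho=R^{3/2}$, where $A\ge1$ is chosen below. Since $|m^0|$ and $|a^0|$ are at most $K$, and $3d/4\ge\alpha_*$, we have
$$
R\|m^0\|_{\le R}\lesssim_AL^{-\alpha_*},\qquad\|a^0\|_{\le\rho}\lesssim_AL^{-3d/4}\le L^{-\alpha_*}.
$$
At a large good time, (3.7), (4.1) and (4.6) therefore give
$$
\big\||\xi|\hat h\big\|_{\le R}\lesssim R\|m\|_{\le R}+(R\Lambda^{3/2}+R^{1/2})\sqrt E\lesssim_AL^{-\alpha'}.
$$
In the same way, (3.8), (4.5) and (4.6) give $\|S\mu\|_{\le\rho}\lesssim_AL^{-\alpha'}$.

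By (4.1), the conditions of (3.12) hold at all good times after some $t_A$, which depends only on $A$ and $K$. At these times,
$$
E\le C_1A^{-3}(1+t)D+C_AL^{-2\alpha'},\tag{4.10}
$$
where $C_1\ge1$ is independent of $A$. At bad times $E\le E_0D/\varepsilon$, so (4.10) holds there too after increasing $t_A$.

Choose $A^3=2C_1$. Since $E'=-D$, inequality (4.10) becomes
$$
\frac d{dt}\big((1+t)^2E\big)\lesssim(1+t)^{1-2\alpha'/3}\qquad(t\ge t_A).
$$
As $2\alpha'/3<2$ and $E\le E_0$, integration gives (4.3) with $\alpha'$ in place of $\alpha$. Starting from $\alpha=0$, we reach $\alpha_*$ in at most twenty steps. ∎

## 5. Asymptotic behavior

Define $\Phi$ on $\mathbb R^n$ by $\hat\Phi(\xi)=e^{-\sigma|\xi|^3/2}$, and set
$$
c_2=\frac1{24\pi},\qquad c_3=\frac{\Gamma(4/3)}{48\pi\sigma^{1/3}}.
$$

**Theorem 10.** *Let $d\in\{2,3\}$, $u_0-v\in L^1\cap H^1$ and $M=\int(u_0-v)\,dx$. Then*
$$
\lim_{t\to\infty}t^{(d+1)/3}E(t)=c_dM^2,\tag{5.1}
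$$
$$
\lim_{t\to\infty}t^{n/6}\Big\|u(t)-v-\frac M2\,t^{-n/3}\,\Phi\big(y/t^{1/3}\big)\,v'(z)\Big\|_{L^2(\mathbb R^d)}=0.\tag{5.2}
$$

The profile in (5.2) has norm equal to a constant times $|M|t^{-n/6}$, so it is the leading term whenever $M\ne0$. By (2.4), the theorem also gives $\|u(t)-v\|_{H^1}=O(t^{-n/6})$.

*Proof.* Put $h_*=-\frac M2t^{-n/3}\Phi(y/t^{1/3})$, so that $\hat h_*=-\frac M2e^{-\sigma|\xi|^3t/2}$. Plancherel's theorem gives
$$
\frac\sigma2\|\nabla h_*\|^2=\frac{\sigma M^2}{8(2\pi)^n}\int|\xi|^2e^{-\sigma|\xi|^3t}d\xi=c_dM^2t^{-(d+1)/3}.\tag{5.3}
$$
By Theorem 6, all estimates of Section 4 hold with $\alpha=\alpha_*$. In particular, $\Lambda+\|h\|\lesssim1$ at good times. Below, $R=A/L$ and $\rho=R^{3/2}$, and $o(\cdot)$ refers to $t\to\infty$ with $A$ fixed.

**Step 1** (Low frequencies). We claim that
$$
\|m+2\hat h_*\|_{\le R}=o(L^{-n/2}),\qquad\|a\|_{\le\rho}=o(L^{-\alpha_*}).\tag{5.4}
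$$
By dominated convergence, $m(\xi,0)\to M$ as $\xi\to0$, and $a(k,0)\to0$ as $k\to0$. Hence (5.4) holds with $m^0$ and $a^0$ in place of $m$ and $a$. Lemma 9 then proves the claim for $a$, and also for $m$ when $n=1$.

For $n=2$, by (4.7) it suffices to show that $\int_0^t\|X\|_{\le R}\,ds\to0$. Here $\alpha_*=2$, so $I(\infty)<\infty$. For fixed $t_0$, (4.8) gives
$$
\int_{t_0}^t\|X\|_{\le R}\,ds\lesssim_AL^{-1/10}+I(\infty)-I(t_0).
$$
On $(0,t_0)$, the function $\|X\|_{\le1}$ is integrable by (3.1), (2.6) and (2.8). Thus $\int_0^{t_0}\|X\|_{\le R}\,ds\to0$ as $R\to0$, by dominated convergence. Letting $t\to\infty$ and then $t_0\to\infty$ proves the claim.

**Step 2** (The energy). For $N>0$ let
$$
\mathcal T_N=\{t>0:D(t)\le NL^{-2\alpha_*-3}\}.
$$
Large times in $\mathcal T_N$ are good, and $\eta\to0$ along $\mathcal T_N$ by Lemma 2. By (5.4), (3.7), (3.8) and (4.5), at good times we have
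$$
\big\||\xi|(\hat h-\hat h_*)\big\|_{\le R}+\|S\mu\|_{\le\rho}=o(L^{-\alpha_*}).
$$
Along $\mathcal T_N$, Lemma 5 therefore gives
$$
\limsup L^{2\alpha_*}\Big(\|f\|_{H^1}^2+\big\||\xi|\hat h\big\|_{>R}^2\Big)\le CNA^{-3}.
$$
The limit of $L^{\alpha_*}\||\xi|\hat h_*\|_{>R}$ also tends to zero as $A\to\infty$. Since $A$ is arbitrary,
$$
\|f\|_{H^1}+\|\nabla(h-h_*)\|=o(L^{-\alpha_*})\qquad\text{along }\mathcal T_N.
$$
By (3.3) and (5.3), the limit (5.1) holds along $\mathcal T_N$.

Fix $\theta\in(0,\frac12)$. By (2.4) and Theorem 6, there is $N$ such that both $[(1-\theta)t,t]$ and $[t,(1+\theta)t]$ meet $\mathcal T_N$ for all large $t$. Since $E$ is nonincreasing, every limit point of $t^{(d+1)/3}E(t)$ lies between the two numbers $(1\pm\theta)^{-(d+1)/3}c_dM^2$. Letting $\theta\to0$ proves (5.1).

**Step 3** (The profile at good times). Let $\lambda=AL^{-2}\le R$. We estimate $\hat h-\hat h_*$ in three regions.

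For $|\xi|>R$, the bounds on $\nabla h$ and $\nabla h_*$ give
$$
\|\hat h-\hat h_*\|_{>R}\lesssim R^{-1}L^{-\alpha_*}=A^{-1}L^{-n/2}.
$$
For $\lambda<|\xi|\le R$, (3.7) and (5.4) bound the $L^2$ norm by
$$
o(L^{-n/2})+C(1+\lambda^{-1/2})\sqrt E\le\big(CA^{-1/2}+o(1)\big)L^{-n/2}.
$$
For $|\xi|\le\lambda$, we have $\|\hat h_*\|_{\le\lambda}\lesssim\lambda^{n/2}=o(L^{-n/2})$, and we apply (4.2) to $h$. If $n=1$, the time integral in (4.2) is at most $CI(t)\lesssim L^{2/5}$. If $n=2$, it tends to zero by dominated convergence, because $\int_0^\infty\sqrt D<\infty$. In both cases,
$$
\|\hat h\|_{\le\lambda}\le\big(CA^{-1/2}+o(1)\big)L^{-n/2}.
$$

Since $A$ is arbitrary, $\|h-h_*\|=o(L^{-n/2})$ at good times. By Taylor's formula and the Gagliardo–Nirenberg inequality,
$$
\|w+hv'\|\lesssim\|f\|+\|h\|_{L^4}^2\lesssim\sqrt E+\|h\|^{2-n/2}\|\nabla h\|^{n/2}=o(L^{-n/2}).
$$
This proves (5.2) along good times.

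**Step 4** (The profile at all times). Let $t_1=1+E_0/\varepsilon$. For every large $t$ there is a good time $s\in[t-t_1,t]$. By Step 3 and (2.4), both $w(s)$ and $w(t)$ are $O(L^{-n/2})$ in $H^1$. Testing (1.1) over $(s,t)$ with the fixed function $w(t)-w(s)$ gives
$$
\|w(t)-w(s)\|^2\le\|\nabla(w(t)-w(s))\|\sqrt{t_1E(s)}=O(L^{-n-1}).
$$
Finally, $\|h_*(t)-h_*(s)\|=o(L^{-n/2})$ by the explicit formula for $\hat h_*$. Hence (5.2) holds as $t\to\infty$ through all times. ∎

**Remark.** The constant in Theorem 6 is not explicit, because Lemma 2 is proved by compactness. The limits in Theorem 10 depend on the initial state only through its excess mass $M$. Dimensions $d\ge4$ are not covered by this argument.
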